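\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Lat}{\mathsf{L}}
\newcommand{\Cp}{\mathsf{C}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{The enhanced movable cone determines GV and GW invariants}
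\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gopakumar--Vafa (GV) and Gromov--Witten (GW) invariants of any projective crepant resolution of a threefold, in every genus and every exceptional curve class, are determined by its movable cone together with a local label on each wall. Exceptional surfaces are allowed, with arbitrary singularities. A flopping wall is labelled by finitely many multiplicities. A wall which contracts a compact surface to a point or to a smooth curve is labelled by intersection numbers and at most one parity. Any other wall is labelled by the germ of its contraction. The invariants are computed by a terminating recursion, which alternates between flops and a universal formula at divisorial walls. For a projective Calabi--Yau threefold, the same recursion reduces all invariants to those of classes which are non-negative on every effective divisor.
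\end{abstract}

\maketitle

\section{Introduction}

\noindent A smooth threefold flopping contraction has finitely many non-zero Gopakumar--Vafa invariants, all of genus zero. Nabijou and Wemyss \cite{NW} showed that they sit on the walls of the movable cone, once these walls are enhanced with multiplicities.

As soon as a crepant resolution contracts a surface to a point, the enumerative geometry becomes far larger. Typically there are infinitely many non-zero invariants, of unbounded genus, and almost none of their curve classes is dual to a wall. This paper shows that the walls determine all of them nonetheless. The extra information needed lies on the boundary of the movable cone, where divisors are contracted.

\subsection{Walls and their labels}
Throughout, $f\colon X\to Y$ is a morphism with connected fibres from a smooth projective threefold to a normal projective variety, and $K_X$ is $\Q$-linearly equivalent to the pullback of a $\Q$-Cartier divisor. The two main cases are crepant resolutions, and Calabi--Yau threefolds mapping to a point. For each non-zero contracted numerical curve class $\beta$ there are GW invariants $N_{g,\beta}$. The GV invariants $n_{g,\beta}$ are the equivalent data defined by
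\[
\sum_{g,\beta}N_{g,\beta}\,\hbar^{2g-2}Q^\beta=\sum_{g,\beta}\sum_{k\geq1}\frac{n_{g,\beta}}{k}\Big(2\sin\frac{k\hbar}{2}\Big)^{2g-2}Q^{k\beta}.
\]

The relative movable cone is divided into chambers, namely the nef cones of the models $X'\to Y$ obtained by iterated flops. Its \emph{walls} correspond to the elementary birational contractions $\pi\colon X'\to\bar X$ over $Y$. Each is either flopping, or contracts a prime divisor $E$. We call a divisorial wall \emph{regular} if $f(E)$ is a point and $\pi(E)$ is either a point or a smooth curve. The surface $E$ itself may be singular, or even non-normal. The \emph{enhanced movable cone} consists of the chambers together with the following labels, made precise in Section~\ref{sec:walls}.
\[
\begin{tabular}{ll}
\toprule
Wall & Label\\
\midrule
flopping & primitive class $\ell$, multiplicities $n_1,n_2,\ldots$\\
regular, onto a point & the classes $E$ and $E^2$\\
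regular, onto a curve & the classes $E$ and $E^2$, fibre class $F$, genus of the curve\\
other divisorial & the class $E$, the germ of $X'$ along $E$\\
\bottomrule
\end{tabular}
\]
Some regular walls also carry a parity, of the kind which distinguishes $\FF_0$ from $\FF_1$.

\begin{example}\label{ex:running}
Our running example is the crepant resolution of $\frac15(1,1,3)$. It has two compact divisors $E_1\cong\PP^2$ and $E_2\cong\FF_3$. The cone of curves is spanned by the line $\ell=E_1\cap E_2$ and the fibre $F$ of $E_2$. There is one chamber, bounded by two regular walls, and
\[
E_1\cdot(\ell,F)=(-3,1),\quad E_1^2=-3\ell,\qquad E_2\cdot(\ell,F)=(1,-2),\quad E_2^2=-2\ell-5F.
\]
The second wall has genus zero and odd parity. Our results recover every $n_{g,a\ell+bF}$ from this information.
\end{example}

\subsection{Divisorial walls: a universal formula}
Write $Z_X=\exp\big(\sum N_{g,\beta}\hbar^{2g-2}Q^\beta\big)$. The first result says that a divisor $E$ forces $Z_X$ to be the transform of a series supported on the half-space $E\cdot\beta\geq0$.

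\begin{thm}[\ref{thm:regular}, \ref{prop:integral}, \ref{thm:log}]\label{intro:wall}
Let $E\subset X$ be the divisor of a divisorial wall. There is a series $\Cp(\hbar,Q,x)$, depending only on the label of the wall, and there are rational numbers $R_{g,\beta}$, such that
\[
Z_X=\exp\Big(\sum_{g,\ E\cdot\beta\geq0}R_{g,\beta}\,\hbar^{2g-2}Q^\beta\,(1+\hbar^2\partial_x)^{E\cdot\beta}\Big)\exp\Cp\,\Big|_{x=0}.
\]
If the wall is regular, the coefficients of $\Cp$ are the integrals \eqref{eq:integral} over spaces of stable maps to a smooth del Pezzo surface or a smooth conic bundle.
\end{thm}

The geometric content is that at a regular wall the singularities of $E$ are invisible to curve counting. We prove this by perturbing $E$, inside the fixed threefold $X$, to a smooth symplectic hypersurface.

\subsection{Reconstruction}
Call $\beta$ \emph{mobile} if $D\cdot\beta\geq0$ for every effective divisor $D$. If $f$ is birational, no non-zero contracted class is mobile. The following is the main result.

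\begin{thm}[\ref{thm:main}]\label{intro:main}
Every $N_{g,\beta}$ is a polynomial in the invariants $N_{h,\alpha}$ with $h\leq g$ and $\alpha\neq0$ mobile. This polynomial is produced by a terminating recursion whose only input is the enhanced movable cone.
\end{thm}

\subsection{Applications}
For singularities the polynomials are constants.

\begin{cor}[\ref{cor:local}]\label{intro:local}
The GV and GW invariants of a projective crepant resolution of a threefold, in all genera and all exceptional classes, are determined by its enhanced movable cone.
\end{cor}

In this case there are finitely many walls. So when the divisorial walls are regular, a finite list of integers determines the whole theory. Three further consequences are given in Section~\ref{sec:applications}. Every symmetry of the enhanced cone is a symmetry of the invariants, whether or not it is geometric. The enhanced cone determines all positive degree invariants of a smooth minimal threefold of general type. For a genus one fibration, the only additional input is the invariants of the multiples of the fibre.

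\subsection{Earlier work}
For contractions with one-dimensional fibres see \cite{BKL,NW,Zhang}, and \cite{BW} for the classification of smooth irreducible flops. Toric resolutions are governed by the topological vertex \cite{AKMV}. Beyond these cases, it is expected in physics that the perturbative data of a five-dimensional theory determine its BPS spectrum, through conjectural blowup equations \cite{HSW,KKKL}. Corollary~\ref{intro:local} proves a determination statement of this kind by a different recursion. We do not prove the blowup equations. In the opposite direction, \cite{GHMMR,Counting} use computed GV invariants to map out movable cones.

The closest mathematical predecessor is the work of Maulik--Pandharipande \cite{MP}. It implies that the invariants of a class which is negative on a smooth divisor are determined by those of smaller classes and those of the divisor. We borrow this triangularity, together with the dimension counts and the flop formula of Li--Ruan \cite{LR}. Almost complex perturbations near a contraction were used by Wilson \cite{Wi1,Wi2} to study invariants on the contracted ray, and non-normal exceptional surfaces of degree seven appear in the work of Gross \cite{Gross}. Toda \cite{Toda} found constraints on stable pair invariants imposed by an embedded $\PP^2$.

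What is new here is the reconstruction of all classes from the walls, and the reduction of every regular wall to numerical data. We have not reduced the remaining divisorial walls to numerical data; see Remark~\ref{rem:irregular}.

\subsection*{Conventions}
We work over $\C$. GW invariants count connected curves, and are summed over homology classes with the same numerical class. A projective crepant resolution of an algebraic isolated singularity is brought into our setting by compactifying, and resolving at infinity.

We identify algebraic and symplectic GW invariants \cite{LT}. The corresponding identification for relative invariants is used only to evaluate $\Cp$ in Proposition~\ref{prop:integral}. Theorem~\ref{intro:main} does not depend on it.

\section{Walls, deformations and perturbations}\label{sec:walls}

\noindent This section defines the labels. The main work is to replace the divisor of a regular wall by a smooth one.

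\subsection{Models and flopping walls}\label{sec:flops}
A \emph{model} is a variety $X'\to Y$ obtained from $X$ by a sequence of flops of extremal rays over $Y$. Every model is smooth \cite{Kollar} and projective. Strict transform identifies their groups $N^1(X'/Y)_\Z$, and we write $\Lat$ for the dual lattice. Let $\NE(X')\subset\Lat_\R$ be the closed cone of contracted curves, and on $X'$ write $\alpha\leq\beta$ if $\beta-\alpha\in\NE(X')$. Each interval $0\leq\alpha\leq\beta$ contains finitely many lattice points. We set $N_{g,\beta}(X')=0$ for $\beta\notin\NE(X')$.

Consider a flopping wall of $X'$, and let $\ell\in\Lat$ be the primitive class on the contracted ray. A neighbourhood of the flopping curves deforms to one whose compact curves are disjoint $(-1,-1)$-curves \cite{BKL}. Let $n_d$ be the number of these of class $d\ell$. It is the sum of the local GV invariants over the restricted roots of class $d\ell$ \cite{NW}. The label of the wall is $(\ell;n_1,n_2,\ldots)$. We use two known facts.
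\begin{itemize}
\item[(F1)] By \cite{BKL,FP}, $n_{0,d\ell}(X')=n_d$ and $n_{g,d\ell}(X')=0$ for $g>0$.
\item[(F2)] By \cite{LR}, if $X''$ is the flop, then $N_{g,\beta}(X')=N_{g,\beta}(X'')$ for all $g$ and all $\beta\notin\Z\ell$.
\end{itemize}

\subsection{Exceptional surfaces}
For the rest of this section fix a regular wall $\pi\colon X\to\bar X$ with divisor $E$. Then $-E$ is $\pi$-ample, and $K_X$ is numerically trivial on $E$.

We will repeatedly use the following observation. Let $\Gamma$ be a smooth curve along which $E$ is singular, with ideal $I\subset\cO_E$. In any smooth threefold containing $E$, the equation of $E$ lies in the square of the ideal of $\Gamma$. Hence $I/I^2$ is the conormal bundle of $\Gamma$ in that threefold. Applied to $X$, this shows that
\begin{equation}\label{eq:conormal}
I/I^2\text{ is locally free of rank }2\text{ and degree }2-2g(\Gamma).
\end{equation}

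\begin{lemma}\label{lem:point}
If $\pi(E)$ is a point, then $E$ is normal or admits a smoothing.
\end{lemma}
\begin{proof}
The surface $E$ is integral and Gorenstein, with $\omega_E^{-1}$ ample. Suppose it is not normal, and let $\tilde E$ be its normalisation. By Reid's classification \cite{Reid}, $E$ is obtained from $\tilde E$ by gluing the conductor $\tilde\Gamma$, which is isomorphic to a plane conic, along a finite degree two map to $\Gamma\cong\PP^1$. Moreover one of the following holds, where $\sigma$ and $\mathsf f$ are the minimal section and a fibre of $\FF_a$.
\begin{enumerate}
\item $\tilde E\cong\PP(1,1,a)$ for some $a\geq1$.
\item $(\tilde E,\tilde\Gamma)=(\FF_a,\sigma)$, and $K_E^2=a+4$.
\item $(\tilde E,\tilde\Gamma)=(\FF_a,\sigma+\mathsf f)$, and $K_E^2=a+2$.
\end{enumerate}
The ideal of $\Gamma$ is $I=\cO_{\tilde E}(-\tilde\Gamma)$, and $\chi(I/I^2)=4$ by \eqref{eq:conormal}.

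In case (1), $I/I^2$ is torsion-free on $\Gamma$, so it embeds in $\cO(-\tilde\Gamma)/\cO(-2\tilde\Gamma)$. The latter has no sections, since divisorial sheaves on $\PP(1,1,a)$ have no $H^1$. This contradicts $\chi(I/I^2)=4$. In the other cases $\chi(I/I^2)=1-\tilde\Gamma^2$, so $\tilde\Gamma^2=-3$. Thus $a=3$ in case (2) and $a=5$ in case (3).

In case (2) the surface $E$ is unique up to isomorphism, since $\Aut\FF_3$ surjects onto $\Aut\sigma$. Consider the rational scroll $\FF(2,2,1)$, with base coordinates $t_0,t_1$ and fibre coordinates $u,v,y$ of weights $-2,-2,-1$. It contains the conic bundles
\[
t_0u^2+t_1v^2+\epsilon\,y(u+v)=0.
\]
By adjunction these are anticanonically embedded, of degree seven. For $\epsilon=0$ the surface is non-normal, and its normalisation is a $\PP^1$-bundle in which the conductor is a section. So it is $E$. For $\epsilon\neq0$ the discriminant is a multiple of $t_0+t_1$, so the surface is smooth.

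In case (3), choose a degeneration of $\FF_3$ to $\FF_5$ in which the minimal section specialises to $\tilde\Gamma$. This gives a flat family of conics, over which the degree two map to $\PP^1$ extends. Gluing in the family gives a flat deformation of $E$ whose general fibre is the surface of case (2). By openness of versality, $E$ is smoothable.
\end{proof}

Now suppose that $C=\pi(E)$ is a smooth curve. Vanishing for $\cO_X$ and $\cO_X(-E)$ gives $\mathbf R\pi_*\cO_E=\cO_C$. The map $E\to C$ is flat, so its fibres are Gorenstein curves with $h^0(\cO)=1$, $h^1(\cO)=0$ and ample anticanonical bundle. They are therefore plane conics, and $E$ is a conic bundle inside a $\PP^2$-bundle $P\to C$. Write $F$ for the fibre class, so that $E\cdot F=-2$.

A line in a fibre of $P$ has conormal degree $-1$, so by \eqref{eq:conormal} the surface $E$ is not singular along it. Hence if the general fibre is smooth, $E$ has isolated singularities.

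Otherwise the general fibre is a pair of distinct lines. The singular locus of $E$ then consists of a section $B$ and finitely many points. Near each point of $B$ the germs of $P$ and $X$ are both minimal embeddings of $E$, so they are isomorphic. Thus $X$ has coordinates $(w,u,v)$, with $w$ restricting to a coordinate on $C$, in which
\begin{equation}\label{eq:coords}
E=\{q_w(u,v)=0\}
\end{equation}
for a family $q_w$ of non-zero binary quadratic forms. Globally $q$ is a nowhere zero section of $\mathrm{Sym}^2\mathcal N^\vee\otimes\cO(E)$, where $\mathcal N$ is the normal bundle of $B$ in $X$. For a section $\lambda$ of $\mathcal N^\vee\otimes\cO(E)$, write $\Res(q,\lambda)$ for the resultant.

\begin{lemma}\label{lem:lambda}
There are a $C^\infty$ section $\lambda$ of $\mathcal N^\vee\otimes\cO(E)$ and a finite set $Z\subset B$ with the following properties. Away from $Z$, the form $q$ is nondegenerate and $\Res(q,\lambda)\neq0$. Near $Z$, the section $\lambda$ is holomorphic and $\Res(q,\lambda)$ has at worst simple zeros. The set $Z$ may be taken to contain any given point.
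\end{lemma}
\begin{proof}
Let $\tilde B\to B$ be the normalisation of the double cover $\{q=0\}\subset\PP(\mathcal N)$. It is connected, since $E$ is irreducible. Restricting $\lambda$ to the isotropic lines of $q$ gives a section $\tilde\lambda$ of a line bundle on $\tilde B$. Where $q$ is nondegenerate, $\lambda$ and $\tilde\lambda$ determine each other. The norm of $\tilde\lambda$ is $\Res(q,\lambda)$ up to a unit, so this line bundle has degree
\[
d=2\deg\mathcal N^\vee+3E\cdot B.
\]
The discriminant of $q$ has $r=2\deg\mathcal N^\vee+2E\cdot B$ zeros, counted with multiplicity. By \eqref{eq:conormal},
\[
d=\tfrac32r+2g(C)-2.
\]
If $g(C)=0$, then the connected cover $\tilde B$ is branched, so $r\geq2$. Hence $d\geq0$ in all cases.

Near the given point, and near each zero of the discriminant, choose $\lambda$ holomorphic with non-zero resultant. Near $d$ further points choose it holomorphic, with a simple zero of the resultant. The prescribed zeros of $\tilde\lambda$ account for the whole degree. As $\tilde B$ is connected, $\tilde\lambda$ extends smoothly with no other zeros.
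\end{proof}

\subsection{Symplectic perturbations}

\begin{prop}\label{prop:perturb}
At a regular wall there is a smooth family $(S_t)_{0<t\ll1}$ of closed connected real four-dimensional submanifolds of $X$, homologous to $E$, with the following properties. As $t\to0$, they lie in arbitrarily small neighbourhoods of $E$, and their tangent spaces become uniformly close to complex subspaces.
\end{prop}

In particular, given any compact family of K\"ahler forms, $S_t$ is symplectic for all of them once $t$ is small.

\begin{proof}
Let $s$ be the section of $\cO(E)$ defining $E$. By the previous subsection there are three cases.

\emph{Case 1: $E$ has isolated singularities.} Choose a $C^\infty$ section $\phi$ of $\cO(E)$ which is holomorphic and non-zero near the singular points. Let $S_t$ be the zero set of $s_t=s+t\phi$. Near a singular point this is a Milnor fibre. Elsewhere it is a $C^1$-small perturbation of $E$.

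\emph{Case 2: $E$ is a conic bundle, singular along $B$.} Take $\lambda$ and $Z$ from Lemma~\ref{lem:lambda}. Near $Z$ put $\phi=\lambda_w(u,v)$, in the coordinates \eqref{eq:coords}. By a partition of unity, extend $\phi$ so that along $B$ it is locally a $C^\infty$-linear combination of $u$ and $v$, with leading term $\lambda$. Near any singular points off $B$ choose $\phi$ as in Case 1. Again let $S_t=\{s_t=0\}$.

Near $Z$ the equation is $q+t\lambda=0$. This is an affine part of a conic bundle whose discriminant is a multiple of $t^2\Res(q,\lambda)$. The discriminant has simple zeros, so $S_t$ is a smooth complex surface there.

Near any other point of $B$ we may write $s=uv$ and $\phi=\lambda_1u+\lambda_2v$, with $\lambda_1,\lambda_2$ smooth and non-zero. Put $\rho=|u|+|v|$, and set $U=u+t\lambda_2$ and $V=v+t\lambda_1$. On $S_t$ we have $UV=t^2\lambda_1\lambda_2$. It follows that $|U|+|V|\geq c\max(t,\rho)$ for some constant $c>0$. On the other hand
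\[
\partial_us_t=V+O(t\rho),\qquad\partial_vs_t=U+O(t\rho),\qquad\bar\partial s_t=O(t\rho).
\]
So along $S_t$ we have $\partial s_t\neq0$ and $|\bar\partial s_t|=O(t)\,|\partial s_t|$, as required. Finitely many of these neighbourhoods cover $B$.

In both cases $S_t$ is connected. Indeed, the smooth locus of $E$ is connected. Any additional component would lie in a small neighbourhood of the singular locus, which has no fourth homology, whereas a closed symplectic submanifold is homologically non-trivial.

\emph{Case 3: $E$ has a smoothing $\mathcal E\to\Delta$.} By lifting local coordinates, cover $E\subset\mathcal E$ by open sets $U_a$ with holomorphic embeddings $(j_a,t)\colon U_a\to X\times\Delta$ extending the inclusion of $E$. Embed $X$ in a Euclidean space, with tubular retraction $\mathsf r$. For a smooth partition of unity $\chi_a$, set $j=\mathsf r(\sum_a\chi_aj_a)$.

On overlaps, the coordinates of $j_b$ and $j_a$ differ by multiples of $t$. So locally $j=\Psi_t\circ j_a$, where $\Psi_t$ is a smooth family of maps from an open subset of $X$ to $X$, and $\Psi_0$ is the inclusion. Thus $d\Psi_t=\mathrm{id}+O(t)$. Since $j$ is injective on $E$, compactness shows that it embeds $\mathcal E_t$ for small $t$. Take $S_t=j(\mathcal E_t)$.
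\end{proof}

\subsection{The label of a regular wall}
Write $\iota\colon S\hookrightarrow X$ for one of the submanifolds $S_t$, with $t$ small. Its normal bundle has first Chern class $\iota^*E=K_S$. Using Poincar\'e duality on $S$, we get $K_S^2=E^3$ and $\iota_*K_S=E^2$.

We need two standard results on a closed connected symplectic four-manifold $(S,\omega)$ \cite{McDuff,OO,LL1,LL2}. If $c_1(S)$ is a positive multiple of $[\omega]$, then $S$ is deformation equivalent to a del Pezzo surface. If $S$ contains an embedded symplectic sphere of square zero, then $S$ is deformation equivalent to a blowup of a ruled surface, with the sphere in the fibre class. Blowing up points in distinct fibres, we may take the latter to be a smooth conic bundle.

\begin{prop}\label{prop:label}
Up to symplectic deformation, the following hold.
\begin{enumerate}
\item If $\pi(E)$ is a point, then $S$ is a del Pezzo surface of degree $E^3$. The map $\iota_*\colon H_2(S,\Z)\to\Lat$ vanishes on $K_S^\perp$.
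\item If $\pi(E)=C$ is a curve, then $S$ is a smooth conic bundle over a curve of genus $g(C)$, with $8(1-g(C))-E^3$ singular fibres. The map $\iota_*$ sends the fibre class $F_S$ to $F$, and vanishes on $\langle K_S,F_S\rangle^\perp$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $S$ lies in a neighbourhood which retracts onto $E$.

(1) As $\pi$ is elementary, every divisor class restricts in $H^2(E,\R)$ to a multiple of $E$, and ample classes restrict to negative multiples. Hence every divisor class restricts on $S$ to a multiple of $K_S$, and $c_1(S)$ is a positive multiple of an ample K\"ahler class.

(2) Choose a general point $p\in C$. In Case 2 above, include the corresponding point of $B$ in $Z$. Let $w$ be the pullback to $X$ of a local function on $\bar X$ which restricts to a coordinate on $C$ at $p$. Then $S\cap\{w=0\}$ is a small perturbation of a smooth conic, or is obtained from a pair of lines by smoothing the node. It is a symplectic sphere of class $F$, and $w$ trivialises its normal bundle in $S$. So $S$ is a conic bundle.

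We have $c_2(S)=E^3+c_2(X)\cdot E$, and so by Riemann--Roch
\[
K_S^2+c_2(S)=2E^3+c_2(X)\cdot E=12\chi(\cO_E)=12(1-g(C)).
\]
This gives the genus of the base, and $K_S^2=E^3$ gives the number of singular fibres. Finally, for any divisor $D$ the class $D+\frac12(D\cdot F)E$ is pulled back from $\bar X$. Its restriction to $E$ is therefore a multiple of the fibre class, and so $\iota^*D\in\langle K_S,F_S\rangle_\R$.
\end{proof}

Put $g(C)=0$ if $\pi(E)$ is a point. Proposition~\ref{prop:label} determines the deformation type of $S$ unless $E^3=8(1-g(C))$. In that case there are two types, according to whether the intersection form of $S$ is even or odd.

\begin{defn}
The \emph{label} of a regular wall consists of the classes $E$ and $E^2$, together with $F$ and $g(C)$ if $\pi(E)$ is a curve, and the parity of $S$ if $E^3=8(1-g(C))$. Any perturbation $S$ as above may be used. The label of any other divisorial wall consists of the class $E$, the analytic germ of the model along $E$, and the map $H_2(E,\Z)\to N_1(X)$, of which only the part landing in $\Lat$ is recorded.

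The \emph{enhanced movable cone} is the lattice $\Lat$, together with the chambers and all labelled walls. An \emph{isomorphism} of enhanced cones is an isomorphism of lattices which matches chambers, walls and labels.
\end{defn}

By Proposition~\ref{prop:label}, the label of a regular wall determines the pair $(S,\iota_*)$ up to deformation.

\begin{remark}\label{rem:irregular}
Smoothness of the curve $\pi(E)$ is not automatic locally. Blowing up the reduced singular locus of $\C^3/(\Z/2)^2=\{x_0^2=x_1x_2x_3\}$ gives a crepant resolution. The reduced exceptional divisor is relatively anti-ample, and its image is the union of the three axes. Globally these three branches can belong to one irreducible curve; compare \cite{KT}. Such walls are covered by Appendix~\ref{app}.
\end{remark}

\section{Curve counting and divisorial walls}\label{sec:caps}

\noindent This section proves Theorem~\ref{intro:wall} for regular walls, and extracts the recursion that it contains.

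\subsection{Caps}

\begin{defn}\label{def:cap}
Let $E\subset X$ be a divisor. Consider a series with rational coefficients
\[
\Cp=\sum_{g,k\geq0}\ \sum_{\gamma>0}C_{g,\gamma,k}\,\hbar^{2g-2}Q^\gamma\frac{x^k}{k!}.
\]
It is a \emph{cap} for $E$ if there are rational numbers $R_{g,\beta}$, indexed by the classes $\beta>0$ with $E\cdot\beta\geq0$, such that
\begin{equation}\label{eq:wall}
Z_X=\exp\Big(\sum R_{g,\beta}\,\hbar^{2g-2}Q^\beta(1+\hbar^2\partial_x)^{E\cdot\beta}\Big)\exp\Cp\,\Big|_{x=0}.
\end{equation}
\end{defn}

Only finitely many terms contribute to each coefficient of \eqref{eq:wall}.

\begin{lemma}\label{lem:triangular}
Let $\Cp$ be a cap for $E$, and suppose that $E\cdot\beta<0$. Then $N_{g,\beta}$ is a polynomial in the invariants
\[
N_{h,\alpha}\quad\text{with}\quad h\leq g,\quad 0<\alpha<\beta,\quad E\cdot\alpha\geq0.
\]
The polynomial depends only on $\Cp$, the class of $E$, and $\NE(X)$.
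\end{lemma}
\begin{proof}
The logarithm of \eqref{eq:wall} is a sum over connected bipartite graphs, whose vertices are terms of $R$ and of $\Cp$. Every vertex carries a non-zero class. Hence, for every $\alpha>0$,
\[
N_{h,\alpha}=R_{h,\alpha}+P_{h,\alpha},
\]
where $P_{h,\alpha}$ is a polynomial in the $R_{h',\alpha'}$ with $h'\leq h$ and $\alpha'<\alpha$. Here $R_{h,\alpha}$ is understood to be zero if $E\cdot\alpha<0$. The equations with $E\cdot\alpha\geq0$ can be solved inductively for the $R_{h,\alpha}$. Substitute the solutions into $N_{g,\beta}=P_{g,\beta}$.
\end{proof}

\subsection{Regular walls}
Let $S$ be as in Proposition~\ref{prop:label}. Let $P_S=\PP(K_S\oplus\cO)$, with divisor at infinity $S_\infty$. For $\gamma\in H_2(S,\Z)$, consider connected genus $g$ curves in $P_S$ which project to the class $\gamma$, and which meet $S_\infty$ transversally at $k$ labelled fixed points and nowhere else. Write $C^S_{g,\gamma,k}$ for the corresponding relative GW invariant, and set
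\[
\Cp_S=\sum_{g,k\geq0}\ \sum_{\gamma\neq0}C^S_{g,\gamma,k}\,\hbar^{2g-2}Q^{\iota_*\gamma}\frac{x^k}{k!}.
\]
By deformation invariance, $\Cp_S$ depends only on the label of the wall.

\begin{thm}\label{thm:regular}
At a regular wall, $\Cp_S$ is a cap for $E$.
\end{thm}
\begin{proof}
We apply the degeneration formula \cite{LR,IP} to the symplectic cut of $X$ along $S$. It expresses $Z_X$ as a pairing of the disconnected relative theories of $(X,S)$ and $(P_S,S_\infty)$. The two sides carry the same contact orders, and Poincar\'e dual insertions from $H^*(S)$.

We first check that only contracted classes occur. Suppose that $\alpha\in H_2(X)$ is the image of the class of a connected piece, on either side, with a non-zero invariant. By Proposition~\ref{prop:perturb} and deformation invariance, the invariant can be computed using a K\"ahler form in any ample class. So $\alpha$ is non-negative on all ample classes, and positive on them unless the piece is constant or lies in a fibre of $P_S$.

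The classes of the pieces add up to a contracted class. Hence each has degree zero on the pullback $H$ of an ample divisor on $Y$. Any $f$-ample class becomes ample after adding a multiple of $H$, so $\alpha\in\NE(X)$. In particular $K_X\cdot\alpha=0$.

Now consider a connected piece mapping to $(X,S)$, with class $\alpha$ and contact orders $\mu_1,\ldots,\mu_m$. Its virtual complex dimension is
\[
-K_X\cdot\alpha+\sum_i(1-\mu_i)=\sum_i(1-\mu_i).
\]
It can contribute only if all $\mu_i=1$ and all insertions are the unit class. Then $m=E\cdot\alpha\geq0$. Define $R_{g,\alpha}$ to be this invariant, with labelled contacts, divided by $m!$.

On the other side, all contacts are therefore transverse and carry the point class. The pieces with $\gamma\neq0$ give $\Cp_S$. A connected piece with $\gamma=0$ lies in one fibre, so it has $k=1$. It contributes $1$ in genus zero. In genus $g>0$ it contributes zero, because the trivial normal bundle of the fibre produces the factor $\lambda_g^2=0$.

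Gluing along $k$ labelled points has weight $\hbar^{2k}/k!$. Altogether,
\begin{equation}\label{eq:glue}
Z_X=\exp\Big(\sum R_{g,\alpha}\,\hbar^{2g-2}Q^\alpha(\hbar^2\partial_x)^{E\cdot\alpha}\Big)\exp\big(x/\hbar^2+\Cp_S\big)\Big|_{x=0}.
\end{equation}
Conjugation by $\exp(x/\hbar^2)$ replaces $\hbar^2\partial_x$ by $1+\hbar^2\partial_x$, which gives \eqref{eq:wall}.
\end{proof}

\subsection{Evaluating the cap}
Take $S$ to be algebraic, and let $\C^*$ scale the fibres of $K_S$ with weight $z$. Write $\mathsf p$ and $\mathsf e$ for the universal curve and the universal map over $\overline M_{g,k}(S,\gamma)$.

\begin{prop}\label{prop:integral}
For $\gamma\neq0$,
\begin{equation}\label{eq:integral}
C^S_{g,\gamma,k}=\int_{[\overline M_{g,k}(S,\gamma)]^{\vir}}e_{\C^*}\big(-\mathbf R\mathsf p_*\mathsf e^*K_S\big)\prod_{i=1}^k\frac{\ev_i^*[\mathrm{pt}]}{z-\psi_i}.
\end{equation}
\end{prop}
\begin{proof}
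We use relative virtual localisation \cite{GV}. Suppose that a fixed locus has a rubber part over $S_\infty$, possibly disconnected, of class $\gamma'\in H_2(S)$. Let $\mu_1,\ldots,\mu_m$ be its contact orders with $P_S$. Then $\sum\mu_i=k+K_S\cdot\gamma'$, and the rubber space has virtual dimension
\[
-K_S\cdot\gamma'+k+m-1=2k-1+\sum_i(1-\mu_i)<2k.
\]
The $k$ point conditions therefore kill its virtual class.

The remaining fixed maps consist of a stable map to the zero section, with $k$ fibres attached at the marked points. The stable map contributes the Euler class in \eqref{eq:integral}. Each fibre contributes $1/z$ from its deformations, $z$ from matching at the node, and $1/(z-\psi_i)$ from smoothing the node.
\end{proof}

For example, lines in $\PP^2$ give $C^S_{0,\ell,k}=3,-2,1$ for $k=0,1,2$.

\section{Reconstruction via the minimal model programme}\label{sec:main}

\noindent By Theorems~\ref{thm:regular} and~\ref{thm:log}, the divisor of every divisorial wall has a cap which depends only on the label. The resulting recursions take place on different models, and each lowers curve classes with respect to a different order. This section shows that they can be combined so that a single degree decreases.

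Fix an ample divisor $A$ on $X$.

\begin{lemma}\label{lem:mmp}
Suppose that $\beta$ lies in $\NE(X')$ for every model $X'$, and is not mobile. Then there are a model $X'$, a divisorial wall of $X'$ with divisor $E$, and $t>0$, such that $E\cdot\beta<0$ and $A+tE$ is nef on $X'$ over $Y$.
\end{lemma}
\begin{proof}
Choose a prime divisor $E$ with $E\cdot\beta<0$, and $\epsilon>0$ such that $(X,\epsilon E)$ is klt. Run the minimal model programme for this pair over $Y$, with scaling of $A$. It terminates, since we are in dimension three \cite{KM}.

As $K_X$ is trivial over $Y$, each step contracts an $E$-negative ray, whose curves lie in $E$. So each step is a flop, until $E$ itself is contracted. If that never happened, $E$ would be nef on some model, contradicting $E\cdot\beta<0$. Let $X'$ be the model on which $E$ is contracted. By the definition of scaling, $A+tE$ is nef on $X'$ for some $t>0$.
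\end{proof}

In particular, mobility can be read from the enhanced cone. A class is mobile if and only if it is non-negative on every chamber and on the divisor of every divisorial wall.

\begin{thm}\label{thm:main}
For every model $X'$ and every $\beta\neq0$, the invariant $N_{g,\beta}(X')$ is a polynomial in the $N_{h,\alpha}(X)$ with $h\leq g$ and $\alpha\neq0$ mobile. The polynomial can be computed from the enhanced movable cone and the chamber of $X'$.
\end{thm}
\begin{proof}
Call $\beta$ \emph{flopping} if it is a non-zero multiple of the class $\ell$ of some flopping wall.

\emph{Step 1: flopping classes.} Choose a chain of flops from $X'$ to a model having a flopping wall whose class is proportional to $\beta$. Stop at the first such model in the chain. By (F2), the invariant $N_{g,\beta}$ has not changed. On this model $\beta=d\ell$. The invariant is zero if $d<0$, and is given by the label if $d>0$, by (F1).

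\emph{Step 2: vanishing.} If $\beta$ is not flopping, then by (F2) its invariants are the same on all models. They therefore vanish unless $\beta$ lies in $\NE(X')$ for every $X'$. For the classes that remain, $A\cdot\beta$ is a positive integer, and we induct on it.

\emph{Step 3: induction.} If $\beta$ is mobile there is nothing to prove. Otherwise choose $X'$, $E$ and $t$ satisfying the conclusion of Lemma~\ref{lem:mmp}. This conclusion refers only to the enhanced cone.

Apply Lemma~\ref{lem:triangular} on $X'$, using the cap given by the label of the wall. It expresses $N_{g,\beta}$ as a polynomial in the $N_{h,\alpha}(X')$ with $h\leq g$, with $\beta-\alpha\in\NE(X')$ and with $E\cdot\alpha\geq0$. For any such $\alpha$,
\[
A\cdot\alpha\ \leq\ (A+tE)\cdot\alpha\ \leq\ (A+tE)\cdot\beta\ <\ A\cdot\beta.
\]
So each $N_{h,\alpha}(X')$ is covered by Step 1, by Step 2, or by the inductive hypothesis.
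\end{proof}

\begin{example}
In Example~\ref{ex:running}, the first wall applies to $a\ell+bF$ when $b<3a$, and the second applies when $a<2b$. Together they cover all non-zero effective classes.

The surface $S$ of the second wall is $\FF_1$, and its negative section maps to $\ell+F$. This wall gives $N_{0,F}=-2$ and $N_{0,2F}=-\frac14$. For the first wall we have $R_{0,bF}=N_{0,bF}$ and $E_1\cdot bF=b$. Put
\[
y=\sum_b b\,N_{0,bF}\,\mathsf q^b=-2\mathsf q-\tfrac12\mathsf q^2+\cdots.
\]
The genus zero part of \eqref{eq:wall} which is linear in $Q^\ell$ now reads
\[
\sum_bN_{0,\ell+bF}\,\mathsf q^b\equiv 3-2y+\tfrac12y^2\equiv3+4\mathsf q+3\mathsf q^2\pmod{\mathsf q^3}.
\]
The class $\ell+F$ is also reached by the second wall, which gives a check. There the negative section of $\FF_1$ contributes $1$. Joining $R_{0,\ell}=3$ to the unique fibre through a point contributes $3$. The total is again $4$.
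\end{example}

\section{Applications}\label{sec:applications}

\subsection{Crepant resolutions}

\begin{cor}\label{cor:local}
If $f$ is birational, then all $N_{g,\beta}$ and $n_{g,\beta}$ of all models are determined by the enhanced movable cone.

More precisely, let $X_1\to Y_1$ and $X_2\to Y_2$ be projective crepant resolutions. Let $\varphi$ be an isomorphism of their enhanced cones, taking the chamber of $X_1$ to that of $X_2$. Then $n_{g,\beta}(X_1)=n_{g,\varphi(\beta)}(X_2)$ for all $g$ and $\beta$.
\end{cor}
\begin{proof}
The pullback $H$ of an ample divisor is big. So for any divisor $D$, both $kH+D$ and $kH-D$ are $\Q$-effective when $k\gg0$. A mobile contracted class is therefore zero, and the polynomials of Theorem~\ref{thm:main} are constants.
\end{proof}

No relation between the singularities of $Y_1$ and $Y_2$ is assumed. Taking the two resolutions to be models of the same variety, and using (F2), gives the following.

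\begin{cor}
If $f$ is birational and $\varphi$ is an automorphism of its enhanced movable cone, then $N_{g,\beta}(X)=N_{g,\varphi(\beta)}(X)$ for every class $\beta$ which is not flopping.
\end{cor}

\subsection{Minimal threefolds}

\begin{cor}
Let $X$ be a smooth minimal threefold of general type. Then its GW invariants in every non-zero curve class are determined by the enhanced movable cone of the morphism to its canonical model.
\end{cor}
\begin{proof}
An effective class which is not contracted has $K_X\cdot\beta>0$, so its virtual dimension is negative. The other classes are covered by Corollary~\ref{cor:local}.
\end{proof}

\begin{cor}
Suppose that the general fibre of $f$ is a curve, of class $G$. Then the GW invariants of all contracted classes are determined by the enhanced movable cone and the invariants of the classes on the ray $\R_{>0}G$.
\end{cor}
\begin{proof}
A divisor $D$ with $D\cdot G>0$ is $f$-big, so it becomes $\Q$-effective after adding a pullback from $Y$. A mobile class is non-negative on all such $D$, so it lies in $\R_{\geq0}G$.
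\end{proof}

Here $f$ may have two-dimensional fibres. For instance, it may be an elliptic fibration followed by the contraction of curves in its base.

\appendix
\section{Caps for arbitrary divisors}\label{app}

\noindent This appendix is needed only for walls which are not regular. It repeats the dimension count of Theorem~\ref{thm:regular} in logarithmic GW theory.

We use the logarithmic degeneration formula \cite{ACGS,Ran,MR}, in the following form. Let $\mathcal X\to\mathbb A^1$ be a projective semistable degeneration with general fibre $X$. Then $N_{g,\beta}$ is a finite sum over connected rigid tropical curves $\Gamma$ in the dual complex of the special fibre, with vertices decorated by genera and curve classes. After a subdivision placing $\Gamma$ in the one-skeleton, its term is
\begin{equation}\label{eq:log}
\frac{\prod_ew_e}{|\Aut\Gamma|}\,\Big\langle\Delta_\Gamma,\ \bigotimes_v\ev_*[M_v]^{\vir}\Big\rangle.
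\end{equation}
Here the $w_e$ are the edge weights. The space $M_v$ parametrises logarithmic stable maps to the component at $v$, with contact orders given by the edges at $v$. It maps to a sufficiently fine logarithmic modification $\mathrm{Ev}_v$ of the product of the corresponding divisors. The class $\Delta_\Gamma$ is the strict transform in $\prod_v\mathrm{Ev}_v$ of the product of the diagonals. Further subdivision does not change the term.

\begin{thm}\label{thm:log}
Every prime divisor $E\subset X$ has a cap which depends only on the germ of $X$ along $E$, and on the images in $\Lat$ of the contracted classes of $H_2(E,\Z)$.
\end{thm}
\begin{proof}
Blow up $E\times0$ in $X\times\mathbb A^1$. Apply functorial log resolution, and then toroidal semistable reduction. The special fibre has a main component $\tilde X$, which is a log resolution of $(X,E)$ and whose boundary is the reduced preimage of $E$. All other components lie over $E$, and depend only on the germ. Over a general point of $E$ they form a chain of $\PP^1$-bundles.

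The class at each vertex pushes forward to an effective class on $X$, or to zero. These classes add up to $\beta$, so each is contracted and has degree zero on $K_X$.

Consider a vertex $v$ at the main component. Suppose its contacts have orders $\mu_i$ along boundary divisors $D_i$. Let $a_i\geq0$ be the coefficient of $D_i$ in $K_{\tilde X/X}$. Then $M_v$ has virtual dimension
\[
\sum_i\big(1-\mu_i(a_i+1)\big).
\]
Since $X$ is smooth, $a_i=0$ only when $D_i$ is the strict transform of $E$. So \eqref{eq:log} vanishes unless all contacts at all main vertices are transverse, and lie along this strict transform.

If such a vertex has class $\alpha$ on $X$, it has exactly $E\cdot\alpha\geq0$ edges. In particular $\alpha\neq0$, since $\Gamma$ is connected and $\beta\neq0$. The class $\ev_*[M_v]^{\vir}$ is a zero-cycle on the connected variety $\mathrm{Ev}_v$. In homology it is a multiple of a general point, and we write this multiple as $(E\cdot\alpha)!\,R_{g,\alpha}$.

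Now delete the main vertices from $\Gamma$. Their positions are fixed, so $\Gamma$ is rigid if and only if each remaining connected piece is rigid. Over general points of the spaces $\mathrm{Ev}_v$ of the main vertices, $\Delta_\Gamma$ is the product of the corresponding cycles for the pieces. Hence \eqref{eq:log} factors over the main vertices and the pieces.

Define $C_{g,\gamma,k}$ to be the sum of the weights \eqref{eq:log} of all connected pieces with genus $g$, with class $\gamma$ on $X$, and with $k$ labelled legs constrained to general points of $E$. The sum is finite by boundedness of logarithmic maps. Indeed, $\gamma$ and $k$ fix the degree of a piece against a polarisation, which we may take to be a pullback from $X$ plus a divisor supported on the special fibre. The number $C_{g,\gamma,k}$ involves only the components lying over $E$, so it depends only on the data in the statement.

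A piece with $\gamma=0$ lies over a single general point of $E$, so it has $k=1$. There the degeneration is that of a smooth divisor, and these pieces contribute $x/\hbar^2$ as before. Summing over all graphs gives \eqref{eq:glue} with these coefficients, and hence \eqref{eq:wall}.
\end{proof}

\begin{thebibliography}{GHMMR}

\bibitem[ACGS]{ACGS} D.~Abramovich, Q.~Chen, M.~Gross and B.~Siebert, \emph{Decomposition of degenerate Gromov--Witten invariants}, Compos. Math. \textbf{156} (2020).

\bibitem[AKMV]{AKMV} M.~Aganagic, A.~Klemm, M.~Mari\~no and C.~Vafa, \emph{The topological vertex}, Comm. Math. Phys. \textbf{254} (2005).

\bibitem[BW]{BW} G.~Brown and M.~Wemyss, \emph{The classification of smooth 3-fold flops}, arXiv:2610.31073.

\bibitem[BKL]{BKL} J.~Bryan, S.~Katz and N.~C.~Leung, \emph{Multiple covers and the integrality conjecture for rational curves in Calabi--Yau threefolds}, J. Algebraic Geom. \textbf{10} (2001).

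\bibitem[FP]{FP} C.~Faber and R.~Pandharipande, \emph{Hodge integrals and Gromov--Witten theory}, Invent. Math. \textbf{139} (2000).

\bibitem[GHMMR]{GHMMR} N.~Gendler, B.~Heidenreich, L.~McAllister, J.~Moritz and T.~Rudelius, \emph{Moduli space reconstruction and weak gravity}, J. High Energy Phys. (2023).

\bibitem[G+]{Counting} N.~Gendler, N.~MacFadden, L.~McAllister, J.~Moritz, R.~Nally, A.~Schachner and M.~Stillman, \emph{Counting Calabi--Yau threefolds}, arXiv:2310.06820.

\bibitem[GrV]{GV} T.~Graber and R.~Vakil, \emph{Relative virtual localization and vanishing of tautological classes on moduli spaces of curves}, Duke Math. J. \textbf{130} (2005).

\bibitem[Gr]{Gross} M.~Gross, \emph{Deforming Calabi--Yau threefolds}, Math. Ann. \textbf{308} (1997).

\bibitem[HSW]{HSW} M.-x.~Huang, K.~Sun and X.~Wang, \emph{Blowup equations for refined topological strings}, J. High Energy Phys. (2018).

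\bibitem[IP]{IP} E.-N.~Ionel and T.~Parker, \emph{The symplectic sum formula for Gromov--Witten invariants}, Ann. of Math. \textbf{159} (2004).

\bibitem[KKKL]{KKKL} H.-C.~Kim, M.~Kim, S.-S.~Kim and K.-H.~Lee, \emph{Bootstrapping BPS spectra of 5d/6d field theories}, J. High Energy Phys. (2021).

\bibitem[KT]{KT} D.~Klevers and W.~Taylor, \emph{Three-index symmetric matter representations of $SU(2)$ in F-theory from non-Tate form Weierstrass models}, J. High Energy Phys. (2016).

\bibitem[Ko]{Kollar} J.~Koll\'ar, \emph{Flops}, Nagoya Math. J. \textbf{113} (1989).

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[LR]{LR} A.-M.~Li and Y.~Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. \textbf{145} (2001).

\bibitem[LT]{LT} J.~Li and G.~Tian, \emph{Comparison of algebraic and symplectic Gromov--Witten invariants}, Asian J. Math. \textbf{3} (1999).

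\bibitem[LL1]{LL1} T.-J.~Li and A.~Liu, \emph{Symplectic structure on ruled surfaces and a generalized adjunction formula}, Math. Res. Lett. \textbf{2} (1995).

\bibitem[LL2]{LL2} T.-J.~Li and A.~Liu, \emph{Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$}, J. Differential Geom. \textbf{58} (2001).

\bibitem[MP]{MP} D.~Maulik and R.~Pandharipande, \emph{A topological view of Gromov--Witten theory}, Topology \textbf{45} (2006).

\bibitem[MR]{MR} D.~Maulik and D.~Ranganathan, \emph{Logarithmic enumerative geometry for curves and sheaves}, arXiv:2311.14150.

\bibitem[Mc]{McDuff} D.~McDuff, \emph{The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[NW]{NW} N.~Nabijou and M.~Wemyss, \emph{GV and GW invariants via the enhanced movable cone}, arXiv:2109.13289.

\bibitem[OO]{OO} H.~Ohta and K.~Ono, \emph{Notes on symplectic 4-manifolds with $b_2^+=1$, II}, Internat. J. Math. \textbf{7} (1996).

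\bibitem[Ra]{Ran} D.~Ranganathan, \emph{Logarithmic Gromov--Witten theory with expansions}, Algebr. Geom. \textbf{9} (2022).

\bibitem[Re]{Reid} M.~Reid, \emph{Nonnormal del Pezzo surfaces}, Publ. Res. Inst. Math. Sci. \textbf{30} (1994).

\bibitem[To]{Toda} Y.~Toda, \emph{Stable pair invariants on Calabi--Yau threefolds containing $\PP^2$}, Geom. Topol. \textbf{20} (2016).

\bibitem[Wi1]{Wi1} P.~M.~H.~Wilson, \emph{Symplectic deformations of Calabi--Yau threefolds}, J. Differential Geom. \textbf{45} (1997).

\bibitem[Wi2]{Wi2} P.~M.~H.~Wilson, \emph{Flops, Type III contractions and Gromov--Witten invariants for Calabi--Yau threefolds}, in: New trends in algebraic geometry, Cambridge University Press, 1999.

\bibitem[Zh]{Zhang} H.~Zhang, \emph{Gopakumar--Vafa invariants associated to $cA_n$ singularities}, arXiv:2504.03139.

\end{thebibliography}

\end{document}
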